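\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\numberwithin{equation}{section}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\renewcommand{\O}{\mathcal{O}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Linear systems of plane curves of small degree on a cubic}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  The Segre--Harbourne--Gimigliano--Hirschowitz conjecture predicts
  that a standard linear system of plane curves of degree $d$ with
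  multiplicities $m_1\geq\dots\geq m_r$ at general points has the
  expected dimension. Set $k=3d-m_1-\dots-m_9$. We show that the
  dimension exceeds the expected one by at most $k(k-1)$, and that the
  conjecture holds whenever the Euler characteristic has absolute
  value at least $k(k-1)$. For $k\leq 2$ we prove the conjecture
  completely. The number of points and their multiplicities are
  arbitrary.

  The same method bounds the speciality on general K3 and abelian
  surfaces, and solves the interpolation problem on general abelian
  surfaces of type $(2,2n)$. The main step is a theorem of
  Grauert--M\"ulich type which comes from the heat equation.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\LL=\LL(d;m_1,\dots,m_r)$ be the vector space of forms of degree
$d$ on $\P_2$ which vanish to order at least $m_i$ at $r$ general
points $p_i$. Its dimension is at least $\max(0,\chi)$, where
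$$
\chi=\binom{d+2}{2}-\sum_{i=1}^r\binom{m_i+1}{2}.
$$
The difference $\dim\LL-\max(0,\chi)$ is the ``speciality'' of $\LL$,
and $\LL$ is ``non-special'' if it vanishes. Using Cremona
transformations, one reduces the computation of $\dim\LL$ to
``standard'' systems, those with $m_1\geq\dots\geq m_r\geq0$ and
$d\geq m_1+m_2+m_3$. The SHGH conjecture of Segre, Harbourne,
Gimigliano and Hirschowitz \cite{Seg61,Har86,Gim87,Hir89} says that
standard systems are non-special. We allow multiplicities to be zero,
so that we may assume $r\geq9$. The first nine points lie on a cubic,
on which the conditions at these points leave a line bundle of degree
$$
k=3d-m_1-\dots-m_9 .
$$
In this paper we bound the speciality in terms of $k$ alone, and we
prove the conjecture for $k\leq2$. We do not prove the whole
conjecture: for $k\geq3$ the systems with $|\chi|<k(k-1)$ are left
undecided.

The conjecture is classical for $r\leq9$, see \cite{Nag60,Har85}. For
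more points it has mostly been approached by restricting the
multiplicities. It is known, for instance, if all multiplicities are
at most $11$ \cite{DJ07}, if they are equal and at most $42$
\cite{CM00,Dum07}, if they are equal and $r$ is a square \cite{Eva07},
and if $d$ is large in terms of a bound for the multiplicities
\cite{AH00}. The systems with small $k$ are of the opposite kind,
since nine of their multiplicities are close to $d/3$. Results on
nefness, such as the recent theorem on multipoint Seshadri constants
\cite{OAI26}, do not decide these systems when $\chi$ is small either.
Indeed, if $L$ is the class of $\LL$ on the blown-up plane, then
$(L-K)^2>0$ forces $2\chi>\sum_{i\geq10}m_i-k$, so that the
Kawamata--Viehweg theorem requires $\chi$ to grow with the
multiplicities.

We degenerate the problem to the Atiyah ruled surface over an elliptic
curve. Degenerations to elliptic ruled surfaces were used in this
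context by Petrakiev \cite{Pet09}. The work closest to ours is that of
Zahariuc \cite{Zah19}, who studied polarizations of degree $k=1$ along
the elliptic curve and reduced several interpolation problems to a
conjecture about one multiple point on the Atiyah surface. We
translate interpolation on this surface into a question about a
Wronskian of theta functions with values in $\C^k$. For $k=1$ the
classical Wronskian criterion answers the question, and our concern is
with $k\geq2$, where that criterion fails. The rank of the Wronskian
is then governed by $k$ integers, and we prove that consecutive ones
differ by at most one.

The last statement and the shape of its proof are modelled on the
theorem of Grauert and M\"ulich \cite{GM75}. Differentiating a section
with respect to parameters is a familiar device in the study of
multiple points \cite{EKL95}, and the commutator with the heat
operator that we use is standard in the theory of Darboux
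transformations \cite{MS91}.

All varieties are defined over $\C$.

\section{Multiple points and theta functions}

The proofs compare linear systems on different surfaces by writing
their sections as functions of two variables and passing to limits. We
fix the language for this, and introduce the spaces which occur as
limits, ahead of the statements in section~\ref{sec:main}.

\subsection{Interpolation in spaces of functions}

For a tuple $\m=(\mu_1,\dots,\mu_s)$ of non-negative integers, we
write $M=M(\m)=\sum_i\binom{\mu_i+1}{2}$.

\begin{defn}
  Let $W$ be a finite-dimensional space of holomorphic sections of a
  line bundle on a connected complex surface $Y$. We denote by
  $h(W,\m)$ the minimum, over all $(y_1,\dots,y_s)\in Y^s$, of the
  dimension of the space of those $f\in W$ which vanish to order at
  least $\mu_i$ at $y_i$ for all $i$.
\end{defn}

Clearly $h(W,\m)\geq\max(0,\dim W-M)$. The minimum is attained outside
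a proper analytic subset of $Y^s$. It is therefore unchanged if we
multiply $W$ by a unit, or pull it back along a local biholomorphism
from a connected surface. We say that spaces of functions $W_j$
``converge'' to $W$ if they have bases which converge locally
uniformly to a basis of $W$.

\begin{lem}\label{lem:basic}
  The numbers $h(W,\m)$ have the following properties.
  \begin{enumerate}
  \item If $W_j$ converges to $W$, then $h(W_j,\m)\leq h(W,\m)$ for
    all large $j$.
  \item Let $W'\subset W$. Then $h(W',\m)\leq h(W,\m)$. If
    $h(W',\m)=\dim W'-M$, then $h(W,\m)=\dim W-M$.
  \item Let $c\geq 0$ be an integer, and assume that $h(W,\m)=0$ for
    all $\m$ with $M\geq\dim W+c$. Then
    $h(W,\m)\leq\max(0,\dim W-M+c)$ for all $\m$.
  \end{enumerate}
\end{lem}

\begin{proof}
  The number $h(W,\m)$ is the smallest dimension of the kernel of an
  evaluation map $W\to\C^M$. Item~(1) is the semicontinuity of the
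  rank, and (2) is immediate. For (3), add simple points until
  $M\geq\dim W+c$. Each of them lowers $h$ by at most one.
\end{proof}

\subsection{Theta functions}\label{sec:theta}

Fix an integer $k\geq1$ and write $\e(y)=\exp(2\pi\ii y)$. For $\tau$
in the upper half plane $\HH$ and $a\in\Z/k\Z$, set
$$
\theta_a(z,\tau)=\sum_{p\equiv a \bmod k}
\e\Bigl(\frac{\tau p^2}{2k}+pz\Bigr).
$$
These functions are a basis for the sections of a line bundle of
degree $k$ on $E_\tau=\C/(\Z+\tau\Z)$, with factors of automorphy $1$
and $\e(-k\tau/2-kz)$. Every line bundle of degree $k$ on $E_\tau$
takes this form for a suitable choice of origin. Let $\Theta$ be the
column vector of the $\theta_a$. With $t=\tau/(4\pi\ii k)$, one reads
off from the series that
\begin{gather}
  \partial_t\Theta=\partial_z^2\Theta,\label{eq:heat}\\
  \Theta(z+1/k)=S\,\Theta(z),\qquad
  \Theta(z+\tau/k)=\e\Bigl(-\frac{\tau}{2k}-z\Bigr)\,T\,\Theta(z).
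  \label{eq:heisenberg}
\end{gather}
Here $S$ is the diagonal matrix with entries $\e(a/k)$, and $T$
permutes the coordinates cyclically.

Consider the following vectors of entire functions on $\C^2$:
$$
F_j(z,w)=(\partial_z+w)^j\,\Theta(z)
=\partial_x^j\bigl(e^{wx}\Theta(z+x)\bigr)\big|_{x=0}.
$$
Let $V_n=V_n(\tau)$ be the span of the entries of $F_0,\dots,F_{n-1}$.
As a polynomial in $w$, the vector $F_j$ has leading term $w^j\Theta$,
so that $\dim V_n=kn$. Also, $\partial_wF_j=jF_{j-1}$. The elements of
$V_n$ satisfy
$$
f(z+1,w)=f(z,w),\qquad
f(z+\tau,w+2\pi\ii k)=\e(-k\tau/2-kz)f(z,w).
$$
Conversely, $V_n$ contains every entire solution of these equations
which is a polynomial of degree less than $n$ in $w$, because the
leading coefficient of a solution is a linear combination of the
$\theta_a$. The quotient of $\C^2$ by the translations $(1,0)$ and
$(\tau,2\pi\ii k)$ is a non-trivial $\O$-torsor over $E_\tau$. Such a
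torsor is unique up to scaling, and is the complement of the
distinguished section in the Atiyah surface. Thus $V_n$ is the space
of sections of fiber degree less than $n$ of the pull-back of our line
bundle to this torsor.

For $\nu\in\C^*$, let $V_n^\nu$ be the span of the functions
$e^{j\nu w}\theta_a(z+j\nu)$ with $0\leq j<n$.

\begin{lem}\label{lem:confluence}
  There are vectors $F_j^\nu$ which converge locally uniformly to
  $F_j$ as $\nu\to0$, such that the entries of
  $F_0^\nu,\dots,F_{n-1}^\nu$ are a basis of $V_n^\nu$ for every $n$.
\end{lem}

\begin{proof}
  Take for $F_j^\nu$ the $j$th forward difference quotient, with step
  $\nu$, of the function $x\mapsto e^{wx}\Theta(z+x)$ at $x=0$.
\end{proof}

\section{Bounds for the speciality}\label{sec:main}

We can now state our results. The first concerns the plane. It applies
to every standard system with $k\neq0$. A standard system with $k=0$
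has $d=3m_1$ and $m_1=\dots=m_9$, so that its only possible member is
a multiple of the cubic, and it is non-special by the classical case.

\begin{thm}\label{thm:plane}
  Let $m_1\geq\dots\geq m_9\geq0$ and $d\geq m_1+m_2+m_3$, and assume
  that $k=3d-m_1-\dots-m_9$ is positive. Let $m_{10},\dots,m_r$ be any
  non-negative integers, and let $\LL=\LL(d;m_1,\dots,m_r)$.
  \begin{enumerate}
  \item We have $\dim\LL\leq\max\bigl(0,\chi+k(k-1)\bigr)$.
  \item If $|\chi|\geq k(k-1)$, then $\LL$ is non-special.
  \item If $k\leq2$, then $\LL$ is non-special.
  \end{enumerate}
\end{thm}

For example, let exponents denote repetition. By item~(3), the systems
$$
\LL(3m+1;m+1,m^8),\quad \LL(3m+3;(m+1)^7,m^2),\quad
\LL(3m+6;(m+2)^8,m)
$$
remain non-special when any collection of general multiple points is
added. In particular $\LL(1168;390,389^8,39)$, which has $\chi=0$, is
zero.

The second result concerns surfaces with trivial canonical bundle. For
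K3 surfaces the analogue of the SHGH conjecture is due to De~Volder
and Laface \cite{DVL05}, and special systems do exist in the classes
$kH$ with $k\geq2$. In the statement, the meaning of ``general''
depends on the numerical data.

\begin{thm}\label{thm:trivialK}
  Let $\m$ be any tuple of multiplicities.
  \begin{enumerate}
  \item Let $(X,L)$ be a general polarized abelian surface of type
    $(k,n)$, where $k$ divides $n$. Set $\chi=kn-M$ and
    $\delta=(k-1)(k-2)/2$. Then
    $$
    h(H^0(X,L),\m)\leq\max(0,\chi+\delta),
    $$
    and $h(H^0(X,L),\m)=\max(0,\chi)$ if $|\chi|\geq\delta$. In
    particular, the last equality always holds if $k\leq2$.
  \item Let $(X,H)$ be a general primitively polarized K3 surface of
    genus $g\geq2$, let $k\geq1$, and set $\chi=k^2(g-1)+2-M$. Then
    $$
    h(H^0(X,kH),\m)\leq\max\bigl(0,\chi+(k-1)(3k+2)/2\bigr).
    $$
  \end{enumerate}
\end{thm}

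\section{Interpolation on the Atiyah surface}

This section treats the spaces $V_n$, to which the main theorems are
reduced in sections~\ref{sec:proof1} and \ref{sec:proof2}. We fix $k$
and $\m=(\mu_1,\dots,\mu_s)$. A statement is said to hold for ``very
general'' $\tau$ if it holds outside a countable subset of $\HH$.
Since there are only countably many tuples $\m$, this subset can be
chosen independently of $\m$.

\subsection{Differential operators}

Let $K$ be the field of meromorphic functions on
$\C\times\HH\times\C^{2s}$, with coordinates $x$, $\tau$ and
$(z_i,w_i)_{i=1\ldots s}$. Let $K_\tau$ be the analogous field for a
fixed value of $\tau$. We write $\partial=\partial_x$, and use the
subscripts $x$ and $t$ for derivatives. Set
$$
\Psi_i=e^{w_ix+w_i^2t}\,\Theta(x+z_i+2w_it,\tau),
$$
and let $\Psi$ be the $k\times M$ matrix with columns
$$
\Psi_{i\alpha\beta}=\partial_{z_i}^\alpha\partial_{w_i}^\beta\Psi_i,
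\qquad 1\leq i\leq s,\quad \alpha+\beta<\mu_i .
$$
By \eqref{eq:heat}, both $\partial_t\Psi_i$ and $\partial^2\Psi_i$ are
equal to $e^{w_ix+w_i^2t}(w_i^2\Theta+2w_i\Theta'+\Theta'')$, where
primes denote derivatives in the first argument. Hence
\begin{equation}\label{eq:heatPsi}
  \partial_t\Psi=\partial^2\Psi .
\end{equation}

We consider differential operators $R=\sum_jr_j\partial^j$ whose
coefficients are row vectors $r_j\in K^k$. Let $\I$ be the space of
those with $R\Psi=0$, and let $\I_n\subset\I$ be the subspace of
operators of order less than $n$. Define $\I^\tau$ and $\I_n^\tau$ in
the same way over $K_\tau$. For a subspace $W\subset V_n(\tau)$, let
$W^\dagger$ be the $K_\tau$-span of the operators $\sum r_j\partial^j$
with $r_j\in\C^k$ and $\sum r_jF_j\in W$.

\begin{lem}\label{lem:duality}
  We have $h(W,\m)=\dim_{K_\tau}(\I^\tau\cap W^\dagger)$. For very
  general $\tau$ and all $n$, we have
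  $h(V_n,\m)=\dim_{K_\tau}\I_n^\tau=\dim_K\I_n$.
\end{lem}

\begin{proof}
  Let $f=\sum r_jF_j$ with $r_j\in\C^k$. Then
  $$
  \sum_jr_j\partial^j\Psi_i=e^{w_ix+w_i^2t}f(x+z_i+2w_it,w_i).
  $$
  For fixed $x$ and $\tau$, the exponential is a unit and
  $(z_i,w_i)\mapsto(x+z_i+2w_it,w_i)$ is an automorphism of $\C^2$.
  Thus $\sum r_j\partial^j\Psi$ vanishes at a given point if and only
  if $f$ vanishes to order at least $\mu_i$ at $(x+z_i+2w_it,w_i)$ for
  all $i$. The first claim follows, because the rank of a holomorphic
  matrix over the field of meromorphic functions is the maximum of its
  ranks at points. For the second, note that a non-zero minor can
  vanish identically on the slice with given $\tau$ only for a
  discrete set of values of $\tau$.
\end{proof}

\begin{lem}\label{lem:independence}
  Fix $\tau$ and the $(z_i,w_i)$, with the numbers $e^{w_i}$ pairwise
  distinct. For every non-zero row vector $c\in\C^k$, the $M$ entries
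  of $c\Psi$ are linearly independent over $\C$ as functions of $x$.
\end{lem}

\begin{proof}
  Suppose that $\sum\gamma_{i\alpha\beta}\,c\Psi_{i\alpha\beta}=0$.
  By the Leibniz rule, this relation has the form
  $$
  \sum_{i,\beta}x^\beta e^{w_ix}g_{i\beta}(x)=0,
  $$
  where the $g_{i\beta}$ have period $1$. Replace $x$ by $x+q$ with
  $q\in\Z$. The sequences $(q^\beta e^{w_iq})_{q\in\Z}$ are linearly
  independent, so all $g_{i\beta}$ vanish. Assume that some
  $\gamma_{i\alpha\beta}$ is non-zero, and choose $\beta$ maximal for
  this $i$. Then $g_{i\beta}$ is a non-zero multiple of a translate of
  $\sum_\alpha\gamma_{i\alpha\beta}\,\partial_z^\alpha(c\Theta)$. This
  function is not zero, because $c\Theta$ has infinitely many non-zero
  Fourier coefficients. We have reached a contradiction.
\end{proof}

The spaces of leading coefficients are
$$
\Lambda_j=\Bigl\{r_j\ \Big|\ \sum_{b\leq j}r_b\partial^b\in\I\Bigr\}
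\subset K^k .
$$
Since $\partial\circ\I\subset\I$, we have
$\Lambda_j\subset\Lambda_{j+1}$. Moreover,
$\dim\I_n=\sum_{j<n}\dim\Lambda_j$. By lemma~\ref{lem:independence},
the $kn\times M$ matrix $(\partial^j\Psi)_{j<n}$ has rank $M$ for
large $n$. Hence $\dim\I_n=kn-M$ and $\Lambda_n=K^k$ for large $n$. If
we set
$$
\ell_a=\min\{j\mid\dim\Lambda_j\geq a\},\qquad 1\leq a\leq k,
$$
it follows that $0\leq\ell_1\leq\dots\leq\ell_k$, and that
\begin{equation}\label{eq:type}
  \dim\I_n=\sum_{a=1}^k\max(0,n-\ell_a),\qquad\sum_{a=1}^k\ell_a=M .
\end{equation}
The spaces $\Lambda_j^\tau\subset K_\tau^k$ are defined likewise. By
lemma~\ref{lem:duality}, they have the same dimensions as the
$\Lambda_j$ if $\tau$ is very general.

\subsection{Translations and the heat equation}

We use two operations on $\I$. The first comes from the points of
order $k$ on the elliptic curve.

\begin{lem}\label{lem:symmetry}
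  Let $(\eta,\lambda,G)$ be either $(1/k,0,S)$ or
  $(\tau/k,-2\pi\ii,T)$.
  \begin{enumerate}
  \item If $\sum r_j\partial^j\in\I$, then
    $\sum r_j(x+\eta)\,G\,(\partial+\lambda)^j\in\I$.
  \item If $\Lambda_j$ has a basis which does not depend on $x$, then
    $\Lambda_j=0$ or $\Lambda_j=K^k$.
  \end{enumerate}
  The same statements hold for $\I^\tau$ and $\Lambda_j^\tau$, for
  every $\tau$.
\end{lem}

\begin{proof}
  By \eqref{eq:heisenberg}, we have
  $\Psi_i(x+\eta)=u_i\,e^{\lambda x}G\,\Psi_i(x)$, where $u_i$ is a
  holomorphic function of $(\tau,z_i,w_i)$ without zeros.
  Differentiation with respect to $z_i$ and $w_i$ gives
  $$
  \Psi(x+\eta)=e^{\lambda x}G\,\Psi(x)\,U,
  $$
  where $U$ is an invertible triangular matrix which does not depend
  on $x$. Substituting $x+\eta$ for $x$ in
  $\sum r_j\partial^j\Psi=0$ yields (1).

  In the situation of (2), it follows that $\Lambda_j$ is stable under
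  right multiplication by $S$ and $T$. The eigenvalues of $S$ are
  distinct, so $\Lambda_j$ is spanned by coordinate vectors. These are
  permuted transitively by $T$.
\end{proof}

The second operation requires $\tau$ to vary. For an operator $R$ with
coefficients in $K$, put
$$
R^\sharp=R_t-R_{xx}-2R_x\partial ,
$$
where the subscripts indicate that the coefficients are
differentiated. Equation~\eqref{eq:heatPsi} gives
$(\partial_t-\partial^2)(R\Psi)=R^\sharp\Psi$. Thus $R\in\I$ implies
$R^\sharp\in\I$. Although the heat operator has order two, this
operation raises the order by at most one.

\begin{prop}\label{prop:nogaps}
  We have $\ell_{a+1}-\ell_a\leq1$ for $1\leq a<k$.
\end{prop}

\begin{proof}
  If $R=r_j\partial^j+\dots$ has order at most $j$, then $R^\sharp$
  has order at most $j+1$, and the coefficient of $\partial^{j+1}$ is
  $-2(r_j)_x$. Hence
  $$
  \partial_x\Lambda_j\subset\Lambda_{j+1}.
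  $$
  Suppose that $\ell_{a+1}\geq\ell_a+2$, and let $j=\ell_a$. Then
  $\Lambda_j$ and $\Lambda_{j+1}$ both have dimension $a$, so they are
  equal and $\Lambda_j$ is stable under $\partial_x$. Take the basis
  of $\Lambda_j$ in reduced echelon form. The derivative of a basis
  vector lies in $\Lambda_j$ and vanishes in all pivot positions, so
  it is zero. As $0<a<k$, this contradicts
  lemma~\ref{lem:symmetry}.(2).
\end{proof}

\begin{cor}\label{cor:model}
  Let $\tau$ be very general and $\delta=(k-1)(k-2)/2$. If
  $|kn-M|\geq\delta$, then $h(V_n,\m)=\max(0,kn-M)$.
\end{cor}

\begin{proof}
  We use lemma~\ref{lem:duality}, equation~\eqref{eq:type} and
  proposition~\ref{prop:nogaps}. If $h(V_n,\m)>0$, then
  $\ell_1\leq n-1$, and
  $$
  M\leq k(n-1)+\binom k2=kn+\delta-1 .
  $$
  If $h(V_n,\m)>kn-M$, then $\ell_k\geq n+1$, and
  $$
  M\geq k(n+1)-\binom k2=kn-\delta+1 .
  $$
  The first inequality settles the case $kn-M\leq-\delta$, and the
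  second the case $kn-M\geq\delta$.
\end{proof}

\subsection{Degree two}

Let $k=2$, so that $\ell_1=\lfloor M/2\rfloor$ and
$\ell_2=\lceil M/2\rceil$. Corollary~\ref{cor:model} then computes all
the numbers $h(V_n,\m)$. The limits of plane systems need not be equal
to any $V_n$, however, and to treat them we must also look at the
second coefficient of an operator.

Assume for the moment that $M=2\ell>0$. Then $\I_\ell=0$ and
$\Lambda_\ell=K^2$. There is thus a unique operator
$$
P=P(x,\partial)=\partial^\ell+A\,\partial^{\ell-1}+\dots
$$
whose coefficients are $2\times2$ matrices, the first being the
identity, and whose rows belong to $\I$. Uniqueness and
lemma~\ref{lem:symmetry}.(1) give
\begin{equation}\label{eq:covariance}
  P(x+\eta,\partial+\lambda)=G\,P(x,\partial)\,G^{-1}
\end{equation}
for $G=S$ and $G=T$. Since $ST=-TS$, the same equation holds for
$G=ST$, with $\eta=(1+\tau)/2$ and $\lambda=-2\pi\ii$. Each of these
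three matrices has two distinct eigenvalues and a scalar square.

\begin{lem}\label{lem:noncommuting}
  The matrix $A_x$ commutes with none of $S$, $T$ and $ST$.
\end{lem}

\begin{proof}
  The operator $P^\sharp+2A_xP$ has order less than $\ell$, and its
  rows lie in $\I$. Hence $P^\sharp=-2A_xP$. Suppose that $A_x$
  commutes with $G\in\{S,T,ST\}$, and set $Q=P-GPG^{-1}$. Then
  $Q^\sharp=-2A_xQ$, and \eqref{eq:covariance} gives
  $$
  Q(x+\eta,\partial+\lambda)=-Q(x,\partial).
  $$
  Assume that $Q\neq0$, with leading term $B\,\partial^j$. Comparing
  the coefficients of $\partial^{j+1}$ in $Q^\sharp=-2A_xQ$, we find
  $B_x=0$. But $B(x+\eta)=-B(x)$, so $B=0$, which is absurd.

  Thus $P$ commutes with $G$. If $c\in\C^2$ is a left eigenvector of
  $G$, it follows that $cP=\rho\,c$ for a monic scalar operator $\rho$
  of order $\ell$. This operator annihilates the $2\ell$ entries of
  $c\Psi$. For general values of $\tau$ and the $(z_i,w_i)$, these
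  entries are linearly independent by lemma~\ref{lem:independence}.
  That is impossible for an ordinary differential equation of order
  $\ell$.
\end{proof}

By Cramer's rule, $P$ can be restricted to a very general value of
$\tau$. The restriction has rows in $\I^\tau$, and it still satisfies
\eqref{eq:covariance} and the conclusion of
lemma~\ref{lem:noncommuting}. We keep the notation $P$ and $A$ for it.

\begin{cor}\label{cor:eigenvector}
  If $\tau$ is very general, there is no non-zero row vector
  $c\in\C^2$ with $cA_x\in K_\tau c$.
\end{cor}

\begin{proof}
  Compare the coefficients of $\partial^{\ell-1}$ in
  \eqref{eq:covariance} and differentiate. This gives
  $A_x(x+\eta)\,G=G\,A_x(x)$. The set of lines $\C c$ with
  $cA_x\in K_\tau c$ is therefore stable under the Klein four-group
  which $S$ and $T$ generate in $\mathrm{PGL}_2(\C)$. An orbit of this
  group on $\P_1$ either has four elements or consists of the two
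  eigenlines of some $G\in\{S,T,ST\}$. If the set contains an orbit of
  the first kind, then $A_x$ is scalar. If it contains one of the
  second kind, then $A_x$ commutes with $G$. Both are excluded by
  lemma~\ref{lem:noncommuting}.
\end{proof}

We now drop the assumption on $M$.

\begin{prop}\label{prop:two}
  Let $k=2$ and let $\tau$ be very general. Let $W$ be a vector space
  with $V_n\subset W\subset V_{n+2}$, $\dim W\leq2n+2$ and
  $\partial_wW\subset W$. Then $h(W,\m)=\max(0,\dim W-M)$ for all
  $\m$.
\end{prop}

\begin{proof}
  The spaces $V_n$ and $V_{n+1}$ are covered by
  corollary~\ref{cor:model}. Since $\partial_wF_{n+1}=(n+1)F_n$, every
  other $W$ has one of the forms
  \begin{align*}
    \text{(a)}\quad W&=V_n+\C\,cF_n,\\
    \text{(b)}\quad W&=V_n+\C\,cF_n+\C\,(cF_{n+1}+c'F_n),
  \end{align*}
  with $c,c'\in\C^2$ and $c\neq0$. Put $j=n$ in case (a) and $j=n+1$
  in case (b). By lemma~\ref{lem:basic}.(3), it is enough to show that
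  $h(W,\m)=0$ if $M\geq\dim W$. This inequality reads $M\geq2j+1$ in
  case (a) and $M\geq2j$ in case (b). In both cases $\ell_1\geq j$.

  Suppose that $h(W,\m)>0$. Lemma~\ref{lem:duality} provides a
  non-zero operator $R\in\I^\tau\cap W^\dagger$. As $\I_j^\tau=0$, it
  has order exactly $j$, and we may scale it so that its leading
  coefficient is $c$. If $M>2j$, then $\ell_2>j$ and hence
  $\Lambda_j^\tau=K_\tau c$. This contradicts
  lemma~\ref{lem:symmetry}.(2).

  We are left with case (b) and $M=2j$. Here
  $$
  R=c\,\partial^j+(c'+\kappa c)\,\partial^{j-1}+\dots
  $$
  for some $\kappa\in K_\tau$. Since $R-cP\in\I_j^\tau=0$, we get
  $cA=c'+\kappa c$. Thus $cA_x=\kappa_xc$, contrary to
  corollary~\ref{cor:eigenvector}.
\end{proof}

\section{Proof of theorem~\ref{thm:plane}}\label{sec:proof1}

Set $\m=(m_{10},\dots,m_r)$, and choose a smooth plane cubic
isomorphic to $E_\tau$ with $\tau$ very general.

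\subsection{Nine points on the cubic}

Let $X$ be the blow-up of $\P_2$ at any nine distinct points of the
cubic. Let $H$ be the class of a line, $E_1,\dots,E_9$ the exceptional
curves, and $D\sim-K_X$ the strict transform of the cubic. Put
$$
L=dH-\sum_{i=1}^9m_iE_i,\qquad L_0=L-m_9D,\qquad b=L_0^2 .
$$
By the assumptions on $d$ and the $m_i$, the class $L_0$ is a
non-negative combination of
$$
H,\quad H-E_1,\quad 2H-E_1-E_2,\quad
3H-E_1-\dots-E_i\quad(3\leq i\leq8).
$$
Each of these is the pull-back of an irreducible curve of non-negative
self-intersection on a partial blow-up. Hence $L_0$ is nef, and so is
$D$. We have $L_0\cdot D=k>0$ and $b\equiv k\bmod2$. Since
$(D+E_9)^2=1$ and $L_0\cdot(D+E_9)=k$, the Hodge index theorem gives
$0\leq b\leq k^2$.

For $j\leq m_9$ the class $L-jD-K_X$ is nef and big. The same is true
for $j=m_9+1$ if $b>0$. Set
$$
n_-=\begin{cases}m_9+1&\text{if }b>0,\\ m_9&\text{if }b=0,\end{cases}
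\qquad n_+=m_9+1+\lfloor b/k\rfloor .
$$
By the Kawamata--Viehweg theorem, $L-jD$ has no higher cohomology for
$j\leq n_-$. In particular,
\begin{equation}\label{eq:h0}
  h^0(X,L)=km_9+1+\frac{b+k}{2}=\chi+M .
\end{equation}
Let $N=\O_D(D)$, and let $W_j$ be the image of the restriction map
$$
H^0(X,L-jD)\to H^0(D,L|_D\otimes N^{-j}).
$$
This map is surjective for $0\leq j<n_-$. For $j\geq n_+$ its source
is zero, because $L_0$ is nef and $L_0\cdot(L-jD)=b-(j-m_9)k<0$.

\subsection{Degeneration}

We first pass to the normal bundle of $D$, and then let $N$ tend to
the trivial bundle.

\begin{lem}\label{lem:limit}
  There is a vector space $W$ of dimension $\chi+M$ such that
  $V_{n_-}\subset W\subset V_{n_+}$, $\partial_wW\subset W$ and
  $\dim\LL\leq h(W,\m)$.
\end{lem}

\begin{proof}
  Given $\nu\in\C^*$, choose the nine points so that $N^{-1}$ is the
  line bundle on $E_\tau$ with the constant factors of automorphy $1$
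  and $\e(-k\nu)$. Choose the origin of $D$ so that $L|_D$ is the line
  bundle of section~\ref{sec:theta}. The functions $\theta_a(z+j\nu)$
  are then a basis for the sections of $L|_D\otimes N^{-j}$. By
  semicontinuity in the position of the points,
  $\dim\LL\leq h(H^0(X,L),\m)$.

  Near a point of $D$, choose coordinates $(z,u)$ on $X$ such that
  $D=\{u=0\}$ and $z$ extends the given coordinate on $D$. Choose $u$
  and a frame of $L$ so that they induce the above trivializations of
  $N^{-1}$ and $L|_D$. Take a basis of $H^0(X,L)$ adapted to the
  filtration by the order of vanishing along $D$. If a basis element
  $f$ has order $j$, then $\varepsilon^{-j}f(z,\varepsilon u)$
  converges to $u^j\bar f(z)$ as $\varepsilon\to0$, where $\bar f$ is
  the image of $f$ in $W_j$. Lemma~\ref{lem:basic}.(1) gives
  $$
  h(H^0(X,L),\m)\leq h\Bigl(\bigoplus_ju^jW_j,\m\Bigr).
  $$
  The substitution $u=e^{\nu w}$ turns $\bigoplus_ju^jW_j$ into a
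  space $W^\nu$ of entire functions with
  $$
  V_{n_-}^\nu\subset W^\nu\subset V_{n_+}^\nu,\qquad
  \dim\LL\leq h(W^\nu,\m).
  $$
  This space has dimension $\chi+M$ and is spanned by eigenfunctions
  of $\partial_w$.

  Use the bases of lemma~\ref{lem:confluence} to view the $W^\nu$ as
  points of one Grassmannian. By compactness, there is a sequence
  $\nu\to0$ along which $W^\nu$ converges to a space $W$ with
  $V_{n_-}\subset W\subset V_{n_+}$. Derivatives converge as well, so
  $W$ is stable under $\partial_w$. A second application of
  lemma~\ref{lem:basic}.(1) gives $\dim\LL\leq h(W,\m)$.
\end{proof}

\subsection{End of the proof}

Let $W$ be as in lemma~\ref{lem:limit}. Put $\gamma=k(k+1)/2-1$, so
that $\gamma+\delta=k(k-1)$. By \eqref{eq:h0} and $b\leq k^2$, we have
$$
\dim V_{n_+}-\dim W\leq\frac{b+k}{2}-1\leq\gamma .
$$
Corollary~\ref{cor:model} and lemma~\ref{lem:basic}.(2) and (3) now
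give
$$
\dim\LL\leq h(V_{n_+},\m)\leq\max(0,kn_+-M+\delta)
\leq\max\bigl(0,\chi+k(k-1)\bigr).
$$
This is item~(1). It implies the whole theorem for $k=1$, and item~(2)
for $\chi\leq-k(k-1)$.

Let $k\geq2$. The codimension of $V_{n_-}$ in $W$ is $1+(b-k)/2$ if
$b>0$, and $1+k/2$ if $b=0$. In both cases it is at most $\gamma$. If
$\chi\geq k(k-1)$, then $kn_--M\geq\delta$, and
corollary~\ref{cor:model} gives $h(V_{n_-},\m)=kn_--M$. By
lemma~\ref{lem:basic}.(2), we obtain $\dim\LL\leq h(W,\m)=\chi$. This
completes item~(2).

Finally, let $k=2$. Then $b\in\{0,2,4\}$, and in each case
$n_+\leq n_-+2$ and $\dim W\leq2n_-+2$. Proposition~\ref{prop:two}
gives $\dim\LL\leq h(W,\m)=\max(0,\chi)$, which is item~(3). \qed

\section{Proof of theorem~\ref{thm:trivialK}}\label{sec:proof2}

The moduli spaces in question are irreducible. By semicontinuity, it
is enough to find one surface in each for which the asserted upper
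bounds hold. Fix a very general $\tau$.

\subsection{Abelian surfaces}

Let $\nu\in\C^*$, and let $\sigma$ have large imaginary part. Consider
$$
Z=\begin{pmatrix}\tau/k&\nu\\ \nu&\sigma\end{pmatrix},\qquad
X=\C^2\big/\bigl(\Z^2+Z(k\Z\oplus n\Z)\bigr).
$$
The surface $X$ carries an ample line bundle $L$ of type $(k,n)$ whose
sections have the basis
$$
\vartheta_{a,j}(z,v)=\sum_{q\equiv j\bmod n}
\e\Bigl(\frac{\sigma q^2}{2}+qv\Bigr)\,\theta_a(z+q\nu,\tau),
\qquad a\in\Z/k\Z,\quad 0\leq j<n .
$$
After replacing $v$ by $v-(n-1)\sigma/2$, the coefficient of $\sigma$
in the exponent is $q(q-n+1)/2$. This number is at most zero for
$0\leq q<n$, and positive for all other $q$. As
$\operatorname{Im}\sigma\to\infty$, a suitable constant multiple of
$\vartheta_{a,j}$ therefore converges locally uniformly to
$\e(jv)\,\theta_a(z+j\nu)$. With $2\pi\ii v=\nu w$, these limits are a
basis of $V_n^\nu$. By lemmas~\ref{lem:basic}.(1) and
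\ref{lem:confluence}, we have
$$
h(H^0(X,L),\m)\leq h(V_n^\nu,\m)\leq h(V_n,\m)
$$
if we first take $\nu$ small and then $\operatorname{Im}\sigma$ large.
Item~(1) follows from corollary~\ref{cor:model} and
lemma~\ref{lem:basic}.(3).

\subsection{K3 surfaces}

We specialize to an elliptic surface, in the manner of \cite{Zah19}.
Let $X_0$ be an elliptic K3 surface with a section $\Sigma$ and a
fiber $E\cong E_\tau$. The class $H=\Sigma+gE$ is primitive and nef,
with $H^2=2g-2$ and $H\cdot E=1$. The class $\Sigma+2E$ is nef and
$(kH-jE)\cdot(\Sigma+2E)=kg-j$. Hence a non-zero section of $kH$
vanishes to order at most $kg$ along $E$.

The deformation space of $(X_0,H)$ is smooth of dimension $19$. Every
integral class which is not proportional to $H$ is algebraic at most
along a smooth hypersurface in it, see \cite[chap.~6]{Huy16}. Choose a
disk through the origin which is not tangent there to any of these
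countably many hypersurfaces. Let $\mathcal X$ be the induced family,
with parameter $\varepsilon$. For all but countably many
$\varepsilon$, the Picard group of $X_\varepsilon$ is generated by
$H$, which is then ample. Moreover, $\O(E)$ does not extend to first
order, so neither does $E$. The normal sequence
$$
0\to\O_E\to N_{E/\mathcal X}\xrightarrow{\ d\varepsilon\ }\O_E\to0
$$
is therefore not split, and $\{d\varepsilon=1\}$ is the torsor of
section~\ref{sec:theta}. Near a point of $E$, choose coordinates
$(z,u,\varepsilon)$ on $\mathcal X$ with $E=\{u=\varepsilon=0\}$, and
a frame of $kH$. We arrange that $z$, $w=du/d\varepsilon$ and the
frame induce the coordinates and the trivialization used in that
section.

By the Kawamata--Viehweg theorem, the germs along $X_0$ of sections of
$kH$ form a free $\C\{\varepsilon\}$-module $\mathcal M$ of rank
$k^2(g-1)+2$, a basis of which restricts to a basis on all nearby
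fibers. Let $\ord$ be the order of vanishing along
$E\subset\mathcal X$, extended to $\mathcal M[1/\varepsilon]$, and put
$\mathcal M'=\{f\mid\ord f\geq0\}$. We have $\ord f\leq kg$ for
$f\in\mathcal M\setminus\varepsilon\mathcal M$. Thus
$\mathcal M\subset\mathcal M'\subset\varepsilon^{-kg}\mathcal M$, and
$\mathcal M'$ is free of the same rank.

For $f\in\mathcal M'$, the function $f(z,\varepsilon w,\varepsilon)$
has a limit as $\varepsilon\to0$. This limit vanishes exactly if
$f\in\varepsilon\mathcal M'$. Otherwise $f=\varepsilon^{-j}f_0$, with
$f_0\in\mathcal M\setminus\varepsilon\mathcal M$ and
$j=\ord f_0\leq kg$. The limit is then the restriction to
$\{d\varepsilon=1\}$ of the initial form of $f_0$ along $E$. It is a
section of fiber degree at most $kg$ on the whole torsor, and so it
lies in $V_{kg+1}$.

Applying this to a basis of $\mathcal M'$, we see that the spaces
$H^0(X_\varepsilon,kH)$, written in the coordinates $(z,w)$, converge
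to a subspace of $V_{kg+1}$. For small $\varepsilon\neq0$,
lemma~\ref{lem:basic} and corollary~\ref{cor:model} give
$$
h(H^0(X_\varepsilon,kH),\m)\leq\max\bigl(0,k(kg+1)-M+\delta\bigr).
$$
Since
$$
k(kg+1)-M+\delta=\chi+k^2+k-2+\delta=\chi+(k-1)(3k+2)/2,
$$
this proves item~(2). \qed

\end{document}
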